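\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\N}{N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Prime factors of integral points on affine quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $f$ be an irreducible quadratic polynomial. We show that, at almost all scales, the coordinates $x$ and $y$ of an integral point on the log Fano surface $xy=f(z)$ have independent prime factorizations. Their large prime factors follow independent Poisson--Dirichlet laws, and their numbers of prime factors are jointly equidistributed in residue classes. In particular the Liouville function of $f(z)$ has mean zero on the surface, and $f(n)$ is $n^{\varepsilon}$-smooth for $\gg X/(\log X)^4$ integers $n\le X$. The proof is an entropy argument on the universal torsor.
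\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $U$ be the complement of the boundary in a log Fano pair over $\Q$. Santens \cite{San} has conjectured how many integral points of bounded height $U$ has and how they are distributed adelically, and he has proved this for toric varieties. The adelic distribution governs the small prime factors of the coordinates. In this paper we study the large prime factors.

On the universal torsor of a toric variety the coordinates satisfy no equation. The simplest log Fano surface for which they do is the affine quadric
\[
U:\quad xy=f(z),
\]
where $f\in\Z[z]$ is a quadratic polynomial, which we always take to be irreducible over $\Q$. Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity, and let $\lambda(n)=(-1)^{\Omega(n)}$. A first form of our main theorem is the following.

\begin{theorem}\label{thm:chowla}
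For every continuous compactly supported function $v$ on $\R_{>0}$ we have
\[
\sum_{n\le X}\frac{\lambda(f(n))}{n}\sum_{d\mid f(n)}v\Big(\frac dn\Big)=o(\log X).
\]
\end{theorem}
Without $\lambda$ the sum has order $\log X$ for nonzero $v\geq 0$, since it counts integral points on $U$. So this is the logarithmically averaged Chowla conjecture for the surface $U$.

\subsection{Manin's conjecture}
The number of points of $U(\Z)$ with $\max(|x|,|y|,|z|)\le B$ is asymptotic to a positive multiple of $B$, and these points equidistribute; see \cite{Hoo,DRS}. For recent work on the conjecture in \cite{San} we refer to \cite{BDOW,CLT}.

A natural class to consider after toric varieties is that of varieties with a torus action of complexity one, such as
\begin{equation}\label{eq:complexityone}
x_1\cdots x_k\,y_1\cdots y_l=f(z).
\end{equation}
Counting points on \eqref{eq:complexityone} means summing a product of divisor functions of $x$ and $y$ over $U(\Z)$. This requires the joint law of all the prime factors of $x$ and $y$. Equidistribution in congruence classes yields points with almost prime coordinates \cite{LS,NS}, but because of the parity problem it cannot determine this law.

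\subsection{Quadratic polynomials}
For the split polynomial $z(z+1)$, Tao \cite{Tao} proved the logarithmic Chowla conjecture, and Ter\"av\"ainen \cite{Ter} proved that the largest prime factors of $n$ and $n+1$ are independent in logarithmic density. Both proofs replace the pair $(n,n+1)$ by $(pn,pn+p)$. For irreducible $f$ there is no such pair, and much less is known; see \cite{Ter2} for results on $\lambda(f(n))$.

The same contrast appears for smooth values. Dartyge \cite{Dar} and Harman \cite{Har} showed that $n^2+1$ is $n^{\varepsilon}$-smooth for a positive proportion of $n$ when $\varepsilon$ is fairly close to $1$. For arbitrary $\varepsilon>0$ there are infinitely many $n$ with $f(n)$ being $n^{\varepsilon}$-smooth, by Schinzel \cite{Sch} for $n^2+1$ and by Bober, Fretwell, Martin and Wooley \cite{BFMW} in general. These constructions take $n$ among the values of an auxiliary nonlinear polynomial, so the sets they produce are sparse by a power of $X$.

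\subsection{Main results}
If $|n|=p_1p_2\cdots$ with primes $p_1\ge p_2\ge\cdots$, put
\[
\mathcal P(n)=\Big(\frac{\log p_1}{\log|n|},\frac{\log p_2}{\log |n|},\dots,0,0,\dots\Big),
\]
and put $\mathcal P(\pm1)=0$. This lies in the compact space $\Delta$ of non-increasing, non-negative sequences with sum at most $1$. Let $\mathrm{PD}$ be the Poisson--Dirichlet law on $\Delta$, which is the limit law of $\mathcal P(n)$ for a random integer $n$.

\begin{theorem}\label{thm:main}
For $i=1,2$ let $\phi_i\colon\Delta\to\C$ be continuous and let $|\zeta_i|=1$. Put
\[
a_i(n)=\zeta_i^{\Omega(n)}\phi_i(\mathcal P(n)),\qquad m_i=\one_{\zeta_i=1}\int\phi_i\,d\mathrm{PD}.
\]
Let $\Phi\colon\R^3\to\C$ be continuous with compact support, and put
\[
E(B)=\frac1B\sum_{(x,y,z)\in U(\Z)}\Phi\Big(\frac xB,\frac yB,\frac zB\Big)\big(a_1(x)a_2(y)-m_1m_2\big).
\]
Then
\[
\lim_{X\to\infty}\frac1{\log\log X}\int_X^{X\log X}|E(B)|\,\frac{dB}B=0 .
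\]
\end{theorem}
In particular $E(B)\to0$ outside a set of $B$ of logarithmic density zero. We also get the following bounds, which hold for every large $X$.

\begin{corollary}\label{cor:smooth}
Let $\varepsilon>0$ and fix a residue class modulo a positive integer. There are $\gg X/(\log X)^4$ positive integers $n\le X$ such that $\Omega(f(n))$ lies in this class and every prime factor of $f(n)$ is at most $n^{\varepsilon}$. The same holds if we ask instead that $f(n)$ have two prime factors larger than $n^{1-\varepsilon}$, counted with multiplicity.
\end{corollary}

These results fall short of the conjecture in \cite{San} for \eqref{eq:complexityone}, because our method needs bounded weights and divisor functions are unbounded. They also do not give Chowla's conjecture for $f(n)$ with all $n$ weighted equally: the inner sum in Theorem \ref{thm:chowla} is essential to the proof.

\subsection{Methods}
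As in \cite{San}, we work on a universal torsor and make use of a non-split N\'eron--Severi torus. Here the torsor is $\SL_2$, and the torus has rational points $K^\times/\Q^\times$, where $K$ is the splitting field of $f$. An integral point of the torsor is an oriented basis $(\alpha,\beta)$ of a lattice in $K$, and $x,y$ are essentially the norms of $\alpha,\beta$. Thus $a_1(x)a_2(y)$ becomes a correlation along the edges of the Farey graph.

The new step is to multiply an edge by an element $\pi\in K$ of prime norm $p$. This hardly changes the factorizations, and it produces a pair of vectors of determinant $p$ which are both divisible by $\pi$. In \S\ref{sec:entropy} we remove the divisibility condition by running Tao's entropy decrement argument \cite{Tao}, in the conditional form of Tao and Ter\"av\"ainen \cite{TT}, along the Farey sequence.

In \S\ref{sec:det} we replace the prime determinants by all determinants. This is a binary problem in primes which depends on a real slope. We solve it on average over the slope, in the spirit of Li and Pan \cite{LP}. What remains is an average over very narrow sectors, which we treat in \S\ref{sec:sectors} by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}. J\"arviniemi and Ter\"av\"ainen \cite{JT} have applied that method to sectors before. The theorems are deduced in \S\ref{sec:counting}.

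\subsection{Conventions and notations}
Implied constants may depend on all data which have been fixed. We write $\mathbb H$ for Shannon entropy and $\mathbb I$ for mutual information. We use the mean value theorem for exponential sums with separated frequencies and van der Corput's derivative tests without comment; see \cite[Ch.~7--9]{IK}.

\section{Preliminaries}
\subsection{Lattices in quadratic fields}
Fix a quadratic field $K$ and a lattice $M\subset K$. Put $V=K\otimes\R$, with norm form $\N$ and a Euclidean structure $|\cdot|$, $\langle\cdot,\cdot\rangle$. Let $[\cdot,\cdot]$ be the determinant in a fixed basis of $M$, so that $[u\xi,u\eta]=\N(u)[\xi,\eta]$. Let $c(\xi)$ be the largest integer dividing $\xi\in M$, and let $M^*$ be the set of primitive vectors.

For $\xi\in V^\times$ let $\theta(\xi)$ be the argument of $\xi$ if $K$ is imaginary, and $\frac12\log|\xi/\bar\xi|$ if $K$ is real. If $\N(\xi/\eta)>0$, then
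\begin{equation}\label{eq:sine}
|[\xi,\eta]|=c_M|\N(\xi)\N(\eta)|^{1/2}\,|\mathrm{sn}(\theta(\eta)-\theta(\xi))|,
\end{equation}
where $\mathrm{sn}$ is $\sin$ or $\sinh$ respectively. We will often use the following two facts.
\begin{enumerate}
\item[(F1)] A circular sector of area $A$ contains $O(1+A/m)$ elements of $M^*$ lying in a given sublattice of index $m$. Indeed, consecutive ones span disjoint triangles of area $\gg m$.
\item[(F2)] Given $\xi\in M^*$ and $h\in\Z$, there are $O(1)$ vectors $\eta\in M$ with $|\eta|\ll|\xi|$ and $[\xi,\eta]=h$.
\end{enumerate}

\begin{lemma}\label{lem:count}\hfill
\begin{enumerate}
\item There is $c>0$ such that, for $m\le T^c$, each class modulo $m$ contains $O(T^2/\#\SL_2(\Z/m))$ pairs $(\alpha,\beta)\in M^2$ with $[\alpha,\beta]=1$ and $|\alpha|,|\beta|\le T$.
\item Let $q\ge1$ and let $J$ be an interval. There are $O(|J|T^2+qT)$ pairs $(\xi,\xi')\in M^*\times M$ with $|\xi|\le T$, $[\xi,\xi']=q$ and $\langle\xi,\xi'\rangle/|\xi|^2\in J$.
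\end{enumerate}
\end{lemma}
\begin{proof}
The first part is the standard consequence of Selberg's uniform spectral gap; see \cite{NS}.

For the second, write $\xi=(u,v)$ and $\xi'=(u',v')$ in coordinates, say with $|v|\le|u|$. Then $\xi'=(u'/u)\xi+(0,q/u)$, so $u'$ lies in an interval of length $O(|u||J|+q)$. Moreover $u'v\equiv-q\pmod u$. So $\gcd(u',u)$ equals $g=\gcd(q,u)$, and each $u'$ allows $O(g)$ values of $v$. Each $u$ thus contributes $O(|u||J|+q)$.
\end{proof}

\subsection{Prime elements}
Fix a multiple $q_0$ of the discriminant of $K$ with $q_0\mathcal O_KM\subset M$. We are free to replace it by a multiple. Call $\pi\in\mathcal O_K$ \emph{admissible} if it is totally positive, $\pi\equiv1\pmod{q_0}$, and $p=\N(\pi)$ is prime. Then $pM\subset\pi M\subset M$, both of index $p$. We write $\pi\mid\xi$ if $\xi\in\pi M$. For fixed small $\delta>0$ put
\[
\Pi(Q)=\{\pi\text{ admissible}:\ Q<\N(\pi)\le(1+\delta)Q,\ 0<\theta(\pi)<\delta\}.
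\]
Distinct elements of $\Pi(Q)$ have distinct norms, and they satisfy $\pi/\sqrt Q=1+O(\delta)$.

Let $\varrho_p$ be the density on $\Z_p$ of the norm of a random unit of $\mathcal O_K\otimes\Z_p$ which is $1$ modulo $q_0$. It is locally constant, and for $p\nmid q_0$ it is $\frac p{p-1}\one_{\Z_p^\times}$. Let $\varrho(b,q)$ be the mean of $\prod_{p\mid q}\varrho_p$ over the class $b$ modulo $q$.

We need Hecke's prime number theorem in the following form, which results in the usual way from Coleman's zero-free region \cite{Col} and Siegel's theorem. There is $c_0>0$ such that for every $A$, uniformly in $q\le(\log Q)^A$ and $|t|,|\tau|\le\exp((\log Q)^{4/3})$,
\begin{equation}\label{eq:hecke}
\sum_{\substack{\pi\in\Pi(Q)\\ \N(\pi)\equiv b\ (q)}}\N(\pi)^{it}e^{i\tau\theta(\pi)}
=c_0\frac{\varrho(b,q)}q\int_Q^{(1+\delta)Q}\frac{x^{it}\,dx}{\log x}\int_0^\delta e^{i\tau\theta}d\theta+O\Big(\frac Q{(\log Q)^A}\Big).
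\end{equation}

\subsection{Stable functions}
Functions on $M^*$ are extended by zero to $M$.
\begin{definition}
A bounded function $F$ on $M^*$ is \emph{stable}, with \emph{multiplier} $\zeta$ of modulus $1$, if for a suitable $q_0$
\[
\sum_{|\alpha|\le T}|F(\pi\alpha)-\zeta F(\alpha)|=o(T^2),
\]
uniformly for admissible $\pi$ with $\N(\pi)\ge\log\log T$ and $|\pi|\le\exp((\log T)^{9/10})$.

It is \emph{balanced} if $\sum_\alpha F(\alpha)b(\alpha)w(\alpha/T)=o(T^2)$ for every periodic function $b$ on $M$ and every $w\in C_c^\infty(V^\times)$.
\end{definition}
Both properties survive multiplication by periodic functions. If $\alpha$ is primitive then so is $\pi\alpha$, unless $\bar\pi\mid\alpha$. So the constant function on $M^*$ is stable. The next three sections prove the following theorem.

\begin{theorem}\label{thm:torsor}
Let $F$ and $G$ be stable, let $F$ be balanced, and let $w,w'\in C_c^\infty(V^\times)$. Put
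\[
C(B)=\frac1B\sum_{[\alpha,\beta]=1}F(\alpha)G(\beta)\,w\Big(\frac\alpha{\sqrt B}\Big)w'\Big(\frac\beta{\sqrt B}\Big).
\]
Then $\int_X^{X\log X}|C(B)|\,dB/B=o(\log\log X)$.
\end{theorem}
We write $F_Y(\xi)=F(\xi)w(\xi/\sqrt Y)$ and $G_Y(\eta)=G(\eta)w'(\eta/\sqrt Y)$.

\begin{lemma}\label{lem:factor}
Let $F$ be stable with multiplier $\zeta$. Let $\mathcal Q$ be a set of powers of $1+\delta$ between $\log\log Y$ and $\exp((\log Y)^{5/6})$, and assume that $L=\sum_{Q\in\mathcal Q}\sum_{\pi\in\Pi(Q)}\N(\pi)^{-1}\ge\delta^{-2}$. Put
\[
\widetilde F(\xi)=\frac\zeta L\sum_{Q\in\mathcal Q}\ \sum_{\pi\in\Pi(Q),\ \pi\mid\xi}F_{Y/Q}(\xi/\pi).
\]
Then $\sum_\xi c(\xi)|F_Y(\xi)-\widetilde F(\xi)|^2\le O(\delta^2Y)+o(Y)$, with an implied constant independent of $\delta$.
\end{lemma}
\begin{proof}
Only $|\xi|\asymp\sqrt Y$ contribute. If $\xi$ is not primitive and $\widetilde F(\xi)\ne0$, then $c(\xi)=\N(\pi)$ for one of our $\pi$, and only this $\pi$ contributes to $\widetilde F(\xi)$. Such $\xi$ give $\ll L^{-2}\sum_\pi\N(\pi)\cdot Y/\N(\pi)^2=Y/L$.

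Let $\omega(\xi)$ be the number of our $\pi$ dividing $\xi$. For primitive $\xi$ we have
\[
|F_Y(\xi)-\widetilde F(\xi)|\ll\Big|\frac{\omega(\xi)}L-1\Big|+\delta\frac{\omega(\xi)}L+e(\xi),\qquad e(\xi)=\frac1L\sum_{\pi\mid\xi}|F(\xi)-\zeta F(\xi/\pi)|.
\]
Counting lattice points as in the Tur\'an--Kubilius inequality gives $\sum(\omega/L-1)^2\ll Y/L$ and $\sum(\omega/L)^3\ll Y$. Hence $\sum e^3\ll Y$, while $\sum e=o(Y)$ by stability. So $\sum e^2=o(Y)$.
\end{proof}

\begin{lemma}\label{lem:multiplier}
A stable function with multiplier $\zeta\ne1$ is balanced.
\end{lemma}
\begin{proof}
Absorb the periodic function into $F$ and put $m(Y)=Y^{-1}\sum F_Y(\xi)$. Lemma \ref{lem:factor} gives
\[
m(Y)=\zeta\sum_{Q\in\mathcal Q}\mu(Q)m(Y/Q)+O(\delta)+o(1),\qquad\mu(Q)=\frac{\#\Pi(Q)}{LQ},
\]
and $\mu$ has mass $1+O(\delta)$. Use this first with $(\log Y)^{3/4}\le\log Q\le(\log Y)^{4/5}$. Then apply it to each $m(Y/Q)$ with the range $[\log Y,(\log Y)^A]$, where $A$ is large in terms of $\delta$.

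By \eqref{eq:hecke}, the first weight $\mu((1+\delta)^k)$ is asymptotically proportional to $1/k$. So shifting $k$ by $O_\delta(\log\log Y)$ changes it by $o(1)$ in $\ell^1$. Hence $m(Y)=\zeta m(Y)+O(\delta)+o(1)$, and $\delta$ is arbitrary.
\end{proof}

\section{Narrow sectors}\label{sec:sectors}
\begin{proposition}\label{prop:sectors}
Let $F$ be stable and balanced, and let $c>0$. Uniformly for $(\log Y)^c\le H\le\log Y$ we have
\[
\int\Big|\sum_{\theta<\theta(\xi)\le\theta+H/Y}F_Y(\xi)\Big|^2d\theta=o(H^2).
\]
\end{proposition}
By a partition of unity we may assume that $w$ has small support, near which we fix a branch of $\theta$.

\subsection{Mean values}
By \eqref{eq:sine}, the distinct values of $\theta$ at lattice points with $|\N(\xi)|\ll Z$ in one component of $V^\times$ are $\gg1/Z$ apart. The ray through a point $\xi$ with $|\N(\xi)|\asymp Z$ contains $O(c(\xi))$ points of this size. So for coefficients supported on such points,
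\begin{equation}\label{eq:mean}
\int_{-T}^T\Big|\sum_\xi a(\xi)e^{i\tau\theta(\xi)}\Big|^2d\tau\ll(T+Z)\sum_\xi c(\xi)|a(\xi)|^2 .
\end{equation}
If a vector occurs several times, possibly with different branches of $\theta$, this remains true with $|a(\xi)|$ replaced by the sum of the absolute values of its coefficients. Put
\[
A_Z(\tau)=\sum_\alpha F_Z(\alpha)e^{i\tau\theta(\alpha)},\qquad S_Q(\tau)=\sum_{\pi\in\Pi(Q)}e^{i\tau\theta(\pi)}.
\]

\begin{lemma}\label{lem:sparse}
If $\mathcal T\subset[-Z^{1.01},Z^{1.01}]$ has measure at most $Z^{1/20}$, then $\int_{\mathcal T}|A_Z|^2\ll Z^2$.
\end{lemma}
\begin{proof}
Let $w_1\ge0$ be smooth with small support and equal to $1$ on the support of $w$. By duality and Schur's test it suffices to show that
\[
\sum_{\alpha\in M}w_1(\alpha/\sqrt Z)e^{i\tau\theta(\alpha)}\ll Z(1+|\tau|)^{-2}+Z^{19/20}\qquad(|\tau|\le2Z^{1.01}).
\]
For $|\tau|\le Z^{2/5}$ this follows from Poisson summation and integration by parts. Otherwise choose a primitive direction in $M$ in which the third derivative of $\theta$ does not vanish on the support of $w_1$. Along each line in this direction the phase has third derivative of order $\Lambda=|\tau|Z^{-3/2}$. The sum over the line is thus $\ll Z^{1/2}\Lambda^{1/6}+Z^{1/4}\Lambda^{-1/6}\ll Z^{9/20}$, and there are $O(Z^{1/2})$ lines.
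\end{proof}

\subsection{The three ranges of primes}
\begin{proof}[Proof of Proposition \ref{prop:sectors}]
By Plancherel the integral is
\[
\ll\frac{H^2}{Y^2}\int|A_Y(\tau)|^2\min\Big(1,\frac{Y^2}{H^2\tau^2}\Big)d\tau.
\]
By \eqref{eq:mean}, the range $|\tau|>Y/\sqrt H$ contributes $O(H)$. So we have to show that $\int|A_Y|^2=o(Y^2)$ over $|\tau|\le Y/\sqrt H$.

Fix $\delta$. Let $\mathcal Q_1,\mathcal Q_2,\mathcal Q_3$ consist of the powers of $1+\delta$ in
\[
[(\log Y)^{c/A},(\log Y)^{c/2}],\quad[(\log Y)^{100},(\log Y)^A],\quad[e^{(\log Y)^{4/5}},e^{(\log Y)^{5/6}}].
\]
Here $A=A(\delta)$ is so large that the corresponding sums $L_i$ are at least $\delta^{-2}$. By Lemma \ref{lem:factor} and \eqref{eq:mean}, each of the functions
\[
\widetilde A_i=\frac\zeta{L_i}\sum_{Q\in\mathcal Q_i}S_QA_{Y/Q}
\]
satisfies $\int_{-Y}^Y|A_Y-\widetilde A_i|^2\le O(\delta^2Y^2)+o(Y^2)$. We split the range of $\tau$ into three sets $\mathcal T_i$ and bound $\widetilde A_i$ on $\mathcal T_i$. In the next three paragraphs the constants may depend on $\delta$.

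Let $\mathcal T_1$ be the set where $|S_Q|\le Q^{1-1/400}$ for all $Q\in\mathcal Q_1$. Since $Q\le\sqrt H$, \eqref{eq:mean} gives $\int_{\mathcal T_1}|A_{Y/Q}|^2\ll(Y/Q)^2$. So the $L^2$ norm of $\widetilde A_1$ on $\mathcal T_1$ is $\ll Y\sum_QQ^{-1/400}=o(Y)$.

Let $\mathcal T_2$ be the set of the remaining $\tau$ for which $|S_Q|\le Q^{1-1/100}$ for all $Q\in\mathcal Q_2$. Fix $Q\in\mathcal Q_2$ and $P\in\mathcal Q_1$. Put $\ell=\lceil\log Q/\log P\rceil$, which is bounded, and $Z=YP^\ell/Q\ge Y$. A vector $\xi=\pi_1\cdots\pi_\ell\alpha$ occurs at most $\omega(\xi)^\ell$ times in $S_P^\ell A_{Y/Q}$, where $\omega$ now counts divisors in $\Pi(P)$. Its content $d$ is a product of at most $\ell$ norms of elements of $\Pi(P)$. Since $\sum_{\xi\in dM,\,|\xi|\ll\sqrt Z}\omega(\xi)^{2\ell}\ll Z/d^2$ and $\sum_d1/d\ll1$, \eqref{eq:mean} gives $\int_{-Y}^Y|S_P^\ell A_{Y/Q}|^2\ll Z^2$. On the part of $\mathcal T_2$ where $|S_P|>P^{1-1/400}$ we therefore have
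\[
\int|S_QA_{Y/Q}|^2\ll Q^{2-1/50}P^{-2\ell+\ell/200}Z^2\le Y^2Q^{-1/100},
\]
because $P^\ell\le Q^2$. There are $O(\log\log Y)$ choices for each of $P$ and $Q$, so $\int_{\mathcal T_2}|\widetilde A_2|^2=o(Y^2)$.

Let $\mathcal T_3$ be what remains. Take $Q\in\mathcal Q_2$ and $\ell=\lceil\log Y/\log Q\rceil$. Distinct products of $\ell$ elements of $\Pi(Q)$ have distinct directions, since no two of these elements lie over the same rational prime. Hence $\int_{-Y}^Y|S_Q|^{2\ell}\ll(2Q)^\ell\,\ell!\,Q^\ell$. As $\ell!\le Y^{1/100+o(1)}$, the measure of $\mathcal T_3$ is at most $Y^{3/100+o(1)}$. For $Q\in\mathcal Q_3$, \eqref{eq:hecke} gives
\[
S_Q(\tau)\ll\frac{\#\Pi(Q)}{1+|\tau|}+\frac Q{(\log Y)^{20}}.
\]
Together with Lemma \ref{lem:sparse}, this shows that the part of $\mathcal T_3$ with $|\tau|>(\log Y)^{10}$ contributes $o(Y^2)$ to $\int|\widetilde A_3|^2$. With the trivial bound for $A_{Y/Q}$, it shows that $T_0<|\tau|\le(\log Y)^{10}$ contributes $O(Y^2/T_0)+o(Y^2)$ for any fixed $T_0$. For $|\tau|\le T_0$ we use $A_Y$ itself, which is $o(Y)$ because $F$ is balanced.

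Letting $Y\to\infty$, then $T_0\to\infty$ and then $\delta\to0$ finishes the proof.
\end{proof}

\section{Prime determinants}\label{sec:det}
\begin{proposition}\label{prop:det}
Let $F$ be stable and balanced, let $G$ be bounded, and fix $\delta,c>0$. Uniformly for $(\log Y)^c\le P\le(\log Y)^{1/2}$ we have
\[
\sum_{\pi\in\Pi(P)}\ \sum_{[\xi,\eta]=\N(\pi)}F_Y(\xi)G_Y(\eta)=o\big(Y\,\#\Pi(P)\big).
\]
\end{proposition}
For a function $\nu$ on $\Z$ put $\mathcal B(\nu)=\sum_{\xi,\eta}F_Y(\xi)G_Y(\eta)\nu([\xi,\eta])$. Let $W$ be a large constant, larger than $q_0$, and define
\[
\nu=\frac P{\#\Pi(P)}\one_{\N(\Pi(P))},\qquad
\varphi(x)=\frac P{\#\Pi(P)}\frac{c_0\delta}{\log x}\one_{P<x\le(1+\delta)P},\qquad
\nu^\sharp=\varphi\prod_{p\le W}\varrho_p .
\]
Put $\nu^\flat=\nu-\nu^\sharp$. We need $\mathcal B(\nu)=o(YP)$, which follows from the next two lemmas by letting $W\to\infty$.

\subsection{The periodic part}
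\begin{lemma}
For fixed $W$ we have $\mathcal B(\nu^\sharp)=o(YP)$.
\end{lemma}
\begin{proof}
After splitting $\xi$ and $\eta$ into residue classes we may replace $\nu^\sharp$ by $\varphi$. Fix $\kappa>0$ and split $w$ into pieces supported on sets of diameter $\kappa$. Put $H=\kappa P$.

Consider one piece. By \eqref{eq:sine} there are bounded functions $\varphi_\eta$, supported within $O(P/Y)$ of $\theta(\pm\eta)$, with the following property. We have $\varphi([\xi,\eta])=\varphi_\eta(\theta)+O(\kappa)$ whenever $\theta<\theta(\xi)\le\theta+H/Y$, unless $[\xi,\eta]$ is within $O(\kappa P)$ of a jump of $\varphi$. By (F2) the errors contribute $O(\kappa YP)$ over all pieces together. What remains is at most
\[
\frac YH\int\sum_\eta|G_Y(\eta)\varphi_\eta(\theta)|\,\Big|\sum_{\theta<\theta(\xi)\le\theta+H/Y}F_Y(\xi)\Big|\,d\theta .
\]
The sum over $\eta$ is $O(P)$ by (F1), so this is $o(YP)$ by Proposition \ref{prop:sectors}. Now let $\kappa\to0$.
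\end{proof}

\subsection{The remainder}
\begin{lemma}
We have $|\mathcal B(\nu^\flat)|\le O(YP/\sqrt W)+o(YP)$, with an implied constant independent of $W$.
\end{lemma}
\begin{proof}
Put $L=(\log P)^2$ and cut $V$ into sectors of opening $\asymp L/Y$. By (F1), the vectors $\xi$ in one sector interact with $O(P)$ vectors $\eta$. Let $\psi\ge0$ be smooth, even, compactly supported and equal to $1$ on a sufficiently large interval. Cauchy--Schwarz over the sectors and $\eta$ gives
\begin{equation}\label{eq:cauchy}
|\mathcal B(\nu^\flat)|^2\ll\frac{YP}L\sum_{\xi,\xi'}|\mathcal K(\xi,\xi')|,\qquad
\mathcal K(\xi,\xi')=\sum_{\eta\in M}\psi\Big(\frac{|\eta|}{\sqrt Y}\Big)\nu^\flat([\xi,\eta])\nu^\flat([\xi',\eta]).
\end{equation}
Here $\xi,\xi'$ are primitive, of length $\asymp\sqrt Y$, and in the same sector. By (F2) the terms $\xi=\xi'$ contribute $O(YP\log P)=o(YPL)$ to the sum.

For the other terms we may assume that $q=[\xi,\xi']$ is positive, and we have $q\ll L$. There is a unit $r$ modulo $q$ with $\xi'\equiv r\xi\pmod{qM}$. Put $s=\langle\xi,\xi'\rangle/|\xi|^2\asymp1$. If $h=[\xi,\eta]$ and $h'=[\xi',\eta]$ are $O(P)$, then
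\[
\eta=\frac{h\xi'-h'\xi}q=\frac{sh-h'}q\,\xi+O\Big(\frac P{\sqrt Y}\Big).
\]
For integers $h,h'$, this vector lies in $M$ if and only if $h'\equiv rh\pmod q$. Put
\[
u=\frac Pq\log\frac{h'}{sh},\qquad y=\frac{sh}P\frac{|\xi|}{\sqrt Y}\asymp1 .
\]
Only the $O(P)$ pairs $(h,h')$ with $u\ll1$ matter, and for them $\psi(|\eta|/\sqrt Y)=\psi(yu)+O(q/P)$. The error contributes $o(P)$ to $\mathcal K$.

By Mellin inversion on the compact range of $y$ we can write $\psi(yu)=\int y^{ia}\psi_a(u)\,da$. Here $\psi_a(u)=\int\widehat\psi_a(v)e^{ivu}dv$, with $\widehat\psi_a(v)$ rapidly decreasing in $(a,v)$. Put $D_b(t)=\sum_{h\equiv b\,(q)}\nu^\flat(h)h^{it}$. Then $|\mathcal K|\le\int|\mathcal K_a(s)|\,da+o(P)$, where
\begin{equation}\label{eq:Ka}
\mathcal K_a(s)=\frac qP\sum_{b\ (q)}\int\widehat\psi_a\Big(\frac{tq}P\Big)D_b(a-t)D_{rb}(t)s^{-it}dt .
\end{equation}
We evaluate $D_b$ using \eqref{eq:hecke} for $\nu$, and partial summation and van der Corput's tests for $\nu^\sharp$. This gives
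\[
D_b(t)=\frac{\gamma_b}q\widetilde\varphi(t)+E_b(t),\qquad\widetilde\varphi(t)=\int\varphi(x)x^{it}dx\ll\frac P{1+|t|},
\]
with $E_b(t)\ll_WP(\log P)^{-100}$ for $|t|\le P^2$. Here $\gamma_b$ is $\varrho(b,q)$ minus the same quantity formed with the primes $p\le W$ only. By the formula for $\varrho_p$,
\[
\Gamma(q):=\frac1q\sum_b|\gamma_b|^2\ll\prod_{p\mid q}\frac p{p-1}\sum_{p\mid q,\ p>W}\frac1p,\qquad\text{so}\qquad\sum_{q\ll L}\Gamma(q)\ll\frac LW .
\]

Insert the decomposition of $D_{rb}(t)$ into \eqref{eq:Ka}. The ranges where $|t|$ or $|a-t|$ exceeds $P^2$ are negligible by rapid decay. The term with $\widetilde\varphi$ contributes $(1+|a|)^{-2}(O(P\Gamma(q))+o(P))$.

Let $k(s)$ be the contribution of $E_{rb}$. The mean value theorem gives
\[
\int|D_b(a-t)|^2(1+|t|/P)^{-2}dt\ll P^2\log P.
\]
So by Plancherel both $k$ and $k'/P$ have $L^2$ norm $\ll_W(1+|a|)^{-2}P(\log P)^{-90}$ on $s\asymp1$. By Lemma \ref{lem:count}(2), each interval of length $1/P$ contains the slope $s$ of $O(Y/P)$ pairs $(\xi,\xi')$ with a given $q$. For fixed $q$ and $r$ we thus have
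\[
\sum_{\xi,\xi'}|k(s)|\ll Y\int_{s\asymp1}\Big(|k|+\frac{|k'|}P\Big)ds\ll_W\frac{YP}{(1+|a|)^2(\log P)^{90}} .
\]
There are $O(L^2)$ choices of $(q,r)$, and $O(Y)$ pairs for each $q$. The sum in \eqref{eq:cauchy} is therefore $O(YPL/W)+o(YPL)$.
\end{proof}

\section{Entropy along the Farey sequence}\label{sec:entropy}
For $P=2^j$ define
\[
\mathcal D_j(Y)=\frac P{Y\,\#\Pi(P)}\sum_{\pi\in\Pi(P)}\ \sum_{[\xi,\eta]=\N(\pi)}F_Y(\xi)G_Y(\eta)\Big(\one_{\pi\mid\xi}-\frac1{\N(\pi)+1}\Big),
\]
which we take to be $0$ if $\Pi(P)$ is empty.

\begin{proposition}\label{prop:entropy}
Let $F,G$ be bounded and fix $\delta,\varepsilon>0$. For large $Y$, the sum of $1/j$ over those $j\geq 1$ with $2^j\le(\log Y)^{1/2}$ and $|\mathcal D_j(Y)|>\varepsilon$ is bounded independently of $Y$.
\end{proposition}

\subsection{The random variables}
By (F2), rounding the nonzero values of $F_Y$ and $G_Y$ to a grid of mesh $\varepsilon$ changes $\mathcal D_j$ by $O(\varepsilon)$. So we may assume that they take $O_\varepsilon(1)$ values.

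Choose $R\asymp\sqrt Y$ such that both are supported in the disc of radius $R$. List the primitive vectors in this disc in positive cyclic order as $(\xi_i)_{i\in I}$, where $I$ is a cyclic group of order $\asymp Y$. We have $[\xi_i,\xi_{i+1}]=1$, so $\xi_{i-1}+\xi_{i+1}=k_i\xi_i$ with integers $k_i\ge1$. These vectors form the fan of a smooth complete toric surface, so $\sum k_i=3\#I-12$ by \cite[\S2.5]{Ful}.

Choose $i\in I$ uniformly at random. The letter
\[
\mathbf x_i=\big(k_i,F_Y(\xi_i),G_Y(\xi_i),G_Y(-\xi_i)\big)
\]
has entropy $O_\varepsilon(1)$, since $k_i$ has bounded mean. Put $n_j=3C\cdot 2^j$ for a large constant integer $C$, and let $\mathbf X_j=(\mathbf x_{i+1},\dots,\mathbf x_{i+n_j})$.

For admissible $\pi$ of norm $p$, let $\mathbf r_\pi\in\mathbb P^1(\mathbb F_p)$ be the ratio of the images of $\xi_i$ and $\xi_{i+1}$ in $M/\pi M$. Let $\mathbf R_j=(\mathbf r_\pi)_{\pi\in\Pi(2^j)}$. It takes values in a product $\mathcal R_j$ of projective lines. We write $\mathbf R_{<j}$ and $\mathbf R_{\le j}$ for the tuples of the $\mathbf R_{j'}$ with $j'<j$ and $j'\le j$.

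The product of the primes involved is $Y^{o(1)}$, and $\SL_2(\mathbb F_p)$ acts transitively on $\mathbb P^1(\mathbb F_p)$. So by Lemma \ref{lem:count}(1) the law of $\mathbf R_{\le j}$ is at most a constant times the uniform law. Hence
\begin{equation}\label{eq:uniform}
\mathbb H(\mathbf R_j\mid\mathbf R_{<j})\ge\log\#\mathcal R_j-O(1).
\end{equation}

\begin{lemma}\label{lem:decrement}
Put $\mathbb I_j=\mathbb I(\mathbf X_j;\mathbf R_j\mid\mathbf R_{<j})$. Then $\sum_j2^{-j}\mathbb I_j\ll_\varepsilon1$.
\end{lemma}
\begin{proof}
The word $\mathbf X_j$ determines the coordinates of $\xi_{i+1},\dots,\xi_{i+n_j+1}$ in the basis $(\xi_i,\xi_{i+1})$. Together with $\mathbf R_{\le j}$ it therefore determines the value of $\mathbf R_{\le j}$ at the index $i+n_j$. Split $\mathbf X_{j+1}$ into its two halves and use the chain rule. Since $i+n_j$ is also uniform, we get
\[
\mathbb H(\mathbf X_{j+1}\mid\mathbf R_{\le j})\le2\mathbb H(\mathbf X_j\mid\mathbf R_{\le j})=2\mathbb H(\mathbf X_j\mid\mathbf R_{<j})-2\mathbb I_j .
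\]
Divide by $n_{j+1}$ and sum over $j$.
\end{proof}

\subsection{Removing the divisibility condition}
\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Fix $j$ and write $P=2^j$, $n=n_j$. For $\pi\in\Pi(P)$ of norm $p$ put
\[
Z_\pi=\sum_{n/3<l\le2n/3}\ \sum_{\eta:\ [\xi_{i+l},\eta]=p}F_Y(\xi_{i+l})G_Y(\eta)\Big(\one_{\pi\mid\xi_{i+l}}-\frac1{p+1}\Big).
\]
Let $Z$ be the average of the $Z_\pi$. Since $n/\#I\asymp P/Y$, we have $|\mathcal D_j(Y)|\ll|\mathbb EZ|$.

In a nonzero term, one of $\pm\eta$ makes an angle $O(P/Y)$ with $\xi_{i+l}$. By (F1) it is among $\xi_{i+1},\dots,\xi_{i+n}$ if $C$ is large. Thus $Z_\pi$ is a function of $\mathbf X_j$ and $\mathbf r_\pi$. This function makes sense for every value of $\mathbf r_\pi$, with $\pi M$ replaced by the corresponding sublattice of index $p$. A primitive vector lies in exactly one of these $p+1$ sublattices. So for a fixed word the function has mean zero on $\mathbb P^1(\mathbb F_p)$.

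Write the angle swept out by $\xi_{i+1},\dots,\xi_{i+n}$ as $\mathbf An/Y$. By (F1) and (F2), $Z_\pi\ll1+\mathbf A$ for every value of $\mathbf r_\pi$. Since $|\xi_i+\xi_{i+1}|>R$, the angle between $\xi_i$ and $\xi_{i+1}$ is $\ll1/(R\min(|\xi_i|,|\xi_{i+1}|))$. Counting short vectors and using convexity gives $\mathbb E\mathbf A^{3/2}\ll1$.

Fix a large $A_0$. Consider a word which occurs at some index with $\mathbf A\le A_0$. By Hoeffding's inequality, $|Z|>\varepsilon$ holds on a proportion at most $e^{-\kappa}$ of $\mathcal R_j$, where $\kappa\gg\varepsilon^2A_0^{-2}\#\Pi(P)$ once $j$ is large. Let $\sigma$ be the probability that $\mathbf X_j$ is such a word and $|Z|>\varepsilon$. Conditioning on this event gives
\[
\mathbb H(\mathbf R_j\mid\mathbf X_j)\le\log2+\log\#\mathcal R_j-\sigma\kappa .
\]
By \eqref{eq:uniform} the left side is at least $\log\#\mathcal R_j-\mathbb I_j-O(1)$. So $\sigma\ll(\mathbb I_j+1)/\kappa$, and H\"older's inequality gives
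\[
|\mathcal D_j(Y)|\ll\varepsilon+\Big(A_0^{-3/2}+\frac{A_0^2(\mathbb I_j+1)}{\varepsilon^2\,\#\Pi(2^j)}\Big)^{1/3}.
\]
Take $A_0=\varepsilon^{-2}$, and recall that $\#\Pi(2^j)\asymp_\delta2^j/j$. Then $\mathcal D_j(Y)\ll\varepsilon$, unless $j$ is bounded or $2^{-j}\mathbb I_j\gg_{\delta,\varepsilon}1/j$. Lemma \ref{lem:decrement} bounds the sum of $1/j$ over these exceptions. It remains to rescale $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsor}]
Fix small $\varepsilon=\delta>0$ and $c>0$. Let $P=2^j$ with $(\log Y)^c\le P\le(\log Y)^{1/2}$, and let $\pi\in\Pi(P)$ have norm $p$.

If $\xi,\eta$ are primitive, $[\xi,\eta]=p$ and $\pi\mid\xi$, then they span $\Z\xi+pM=\pi M$. So $(\xi,\eta)=(\pi\alpha,\pi\beta)$ with $[\alpha,\beta]=1$. Let $\zeta,\zeta'$ be the multipliers of $F,G$. Stability, (F2) and $\pi/\sqrt P=1+O(\delta)$ give
\[
\zeta\zeta'\,C(Y/P)=\frac PY\sum_{[\xi,\eta]=p}F_Y(\xi)G_Y(\eta)\one_{\pi\mid\xi}+O(\delta)+o(1).
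\]
We average over $\pi$ and use $P/(p+1)=1+O(\delta)$. By Proposition \ref{prop:det},
\[
|C(Y/2^j)|\le|\mathcal D_j(Y)|+O(\varepsilon)+o(1).
\]

Now choose $Y\in[X,X\log X]$ with density proportional to $1/Y$. Independently choose $j\in[2c\log\log X,\varepsilon\log\log X]$ with probability proportional to $1/j$. If $c$ is small in terms of $\varepsilon$, Proposition \ref{prop:entropy} shows that $|\mathcal D_j(Y)|\le\varepsilon$ with probability $1-O(\varepsilon)$. The function $C$ is bounded by (F2), so $\mathbb E|C(Y/2^j)|\le O(\varepsilon)+o(1)$. The laws of $Y/2^j$ and $Y$ differ by $O(\varepsilon)$ in total variation, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Counting}\label{sec:counting}
\subsection{Universal torsor}
Write $f(z)=az^2+bz+c$ and $D=b^2-4ac$. Let $\rho(x)$ be the number of roots of $f$ modulo $x$. It is classical that $\sum_{x\le T}\rho(x)$ is asymptotic to a positive multiple of $T$.

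The points with $|x|\le\kappa B$ and $y\ll B$ have $z\ll\sqrt{|x|B}$. So their number is $\ll\sum_{x\le\kappa B}\rho(x)\sqrt{B/x}\ll\sqrt\kappa\,B$. The same holds with $x$ and $y$ exchanged. In Theorem \ref{thm:main} we may therefore assume that the first two coordinates do not vanish on the support of $\Phi$.

To $(x,y,z)\in U(\Z)$ attach the binary quadratic form with coefficients $(ax,2az+b,y)$. This identifies $U(\Z)$ with the set of integral forms of discriminant $D$ which satisfy a congruence condition modulo $2a$. There are finitely many $\SL_2(\Z)$-classes of forms of discriminant $D$, and we treat each separately.

Each class is represented by a rational multiple $\mathfrak q$ of the norm form on an oriented lattice $M\subset K=\Q(\sqrt D)$. The forms in the class are
\[
\big(\mathfrak q(\alpha),\ \mathfrak q(\alpha+\beta)-\mathfrak q(\alpha)-\mathfrak q(\beta),\ \mathfrak q(\beta)\big),\qquad[\alpha,\beta]=1.
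\]
The pair $(\alpha,\beta)$ is unique up to the group $\mathcal E$ of norm one units preserving $M$. Choose a continuous function $\vartheta\ge0$ with compact support on $V^\times/\R_{>0}$ such that $\sum_{u\in\mathcal E}\vartheta(u\alpha)=1$. A sum over forms then equals the sum over pairs weighted by $\vartheta(\alpha)$.

Up to $o(1)$, the product of $\vartheta$ and $\Phi$ is a continuous function of $(\alpha,\beta)/\sqrt B$ with compact support in $(V^\times)^2$. It is a uniform limit of finite sums of products of smooth weights $w(\alpha/\sqrt B)w'(\beta/\sqrt B)$, with supports in a fixed compact set. The congruence condition is a finite sum of products of periodic functions of $\alpha$ and of $\beta$. We are thus reduced to sums of the shape in Theorem \ref{thm:torsor}.

\subsection{The functions}
\begin{lemma}\label{lem:functions}
Let $F(\alpha)=a_1(\mathfrak q(\alpha)/a)$ on the primitive vectors in a residue class on which $a\mid\mathfrak q$, and let $F=0$ elsewhere. Then $F$ is stable. If $a_1$ is replaced by $a_1-m_1$, then $F$ is stable and balanced. The same holds for $a_2(\mathfrak q(\beta))$ and $m_2$.
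\end{lemma}
\begin{proof}
Take $q_0$ such that admissible elements preserve the residue class. We have $\mathfrak q(\pi\alpha)=\N(\pi)\mathfrak q(\alpha)$, and the entries of $\mathcal P(pn)$ and $\mathcal P(n)$ differ by $O(\log p/\log|n|)$. Also $|\mathfrak q(\alpha)|\ge T$ for all but $o(T^2)$ vectors with $|\alpha|\le T$. So both functions are stable with multiplier $\zeta_1$; note that $m_1=0$ unless $\zeta_1=1$. If $\zeta_1\ne1$ we conclude by Lemma \ref{lem:multiplier}.

Let $\zeta_1=1$. Primitivity is approximated in density by periodic conditions. So it suffices to show that $\mathcal P(\mathfrak q(\alpha))$ tends to $\mathrm{PD}$ in law when $\alpha$ runs over a residue class with weight $w(\alpha/T)\ge0$.

Fix $\varepsilon>0$, and let $\mathfrak d$ be a product of distinct prime ideals of degree one and norm $>T^\varepsilon$, with $\N(\mathfrak d)\le T^{2-\varepsilon}$. The vectors divisible by $\mathfrak d$ form a sublattice of index $\N(\mathfrak d)$ whose nonzero elements have length $\gg\N(\mathfrak d)^{1/2}$. Their proportion is therefore $(1+o(1))/\N(\mathfrak d)$. Inert primes $>T^\varepsilon$ divide a proportion $o(1)$ of the values $\mathfrak q(\alpha)$. By the prime ideal theorem, the $k$-point intensities of $\mathcal P(\mathfrak q(\alpha))$ converge to $\prod dt_i/t_i$ on products of disjoint intervals inside $\{t_i>0,\ \sum t_i<1\}$. This property, for all $k$, implies convergence to $\mathrm{PD}$ \cite{AKM}; see also \cite{BR}.
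\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write
\[
a_1(x)a_2(y)-m_1m_2=(a_1(x)-m_1)a_2(y)+m_1(a_2(y)-m_2).
\]
By Lemma \ref{lem:functions}, Theorem \ref{thm:torsor} applies to the first term. It applies to the second after the substitution $(\alpha,\beta)\mapsto(\beta,-\alpha)$.
\end{proof}

\subsection{Values of the polynomial}
\begin{proof}[Proof of Theorem \ref{thm:chowla}]
Take $a_1=a_2=\lambda$. Choose $u\in C_c(\R_{>0})$ with integral $1$. Let $\Phi$ be $v(x/z)u(z)$ times a cut-off in $y$ which equals $1$ on a sufficiently large interval. Since $\int u(n/B)B^{-2}dB=1/n$, the sum in the theorem is $\int_1^XE(B)\,dB/B+O(1)$. Cover $[1,X]$ by intervals $[X',X'\log X']$ and apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
For $B/2<x\le B$, every root of $f$ modulo $x$ has a representative $z\in(B,2B]$. This gives $\gg B$ points of $U(\Z)$. Choose $\Phi\ge0$ equal to $1$ at all of them, and supported where $|x|,|y|\asymp B$ and $B/2\le z\le3B$.

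Choose $\phi_1=\phi_2\ge0$ with positive $\mathrm{PD}$-integral. For the first statement let it be supported where the first entry is less than $\varepsilon/2$, and for the second where it exceeds $1-\varepsilon/2$. Detect the class of $\Omega(x)+\Omega(y)$ by roots of unity.

By Theorem \ref{thm:main}, for large $X$ there is $B\in[X/(3\log X),X/3]$ for which $\gg B$ points have $n=z$ as required. Each $n$ comes from at most $2d(f(n))$ points, where $d$ is the divisor function, and $\sum_{n\le3B}d(f(n))^2\ll B(\log B)^3$ by \cite{NT}. By Cauchy--Schwarz there are $\gg B/(\log B)^3\gg X/(\log X)^4$ distinct values of $n$.
\end{proof}

\begin{thebibliography}{BDOW26}
\bibitem[AKM14]{AKM} R. Arratia, F. Kochman and V. S. Miller, \emph{Extensions of Billingsley's theorem via multi-intensities}, preprint, 2014.
\bibitem[BDOW26]{BDOW} C. Bernert, U. Derenthal, J. Ortmann and F. Wilsch, \emph{Integral points over number fields: a Clemens complex jigsaw puzzle}, arXiv:2601.08774.
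\bibitem[BFMW20]{BFMW} J. Bober, D. Fretwell, G. Martin and T. D. Wooley, \emph{Smooth values of polynomials}, J. Aust. Math. Soc. 108 (2020).
\bibitem[BR24]{BR} A. Bharadwaj and B. Rodgers, \emph{Large prime factors of well-distributed sequences}, preprint, 2024.
\bibitem[CLT26]{CLT} Q. Chen, B. Lehmann and S. Tanimoto, \emph{Manin's conjecture for semi-integral curves and $\mathbb A^1$-connectedness}, arXiv:2605.19898.
\bibitem[Col90]{Col} M. D. Coleman, \emph{A zero-free region for the Hecke $L$-functions}, Mathematika 37 (1990).
\bibitem[Dar96]{Dar} C. Dartyge, \emph{Entiers de la forme $n^2+1$ sans grand facteur premier}, Acta Math. Hungar. 72 (1996).
\bibitem[DRS93]{DRS} W. Duke, Z. Rudnick and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).
\bibitem[Ful93]{Ful} W. Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.
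\bibitem[Har08]{Har} G. Harman, \emph{On values of $n^2+1$ free of large prime factors}, Arch. Math. 90 (2008).
\bibitem[Hoo63]{Hoo} C. Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. 110 (1963).
\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.
\bibitem[JT24]{JT} O. J\"arviniemi and J. Ter\"av\"ainen, \emph{Gaussian almost primes in almost all narrow sectors}, Rev. Mat. Iberoam. 40 (2024).
\bibitem[LP09]{LP} H. Li and H. Pan, \emph{Primes in the form $[\alpha p+\beta]$}, J. Number Theory 129 (2009).
\bibitem[LS10]{LS} J. Liu and P. Sarnak, \emph{Integral points on quadrics in three variables whose coordinates have few prime factors}, Israel J. Math. 178 (2010).
\bibitem[MR16]{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem[NS10]{NS} A. Nevo and P. Sarnak, \emph{Prime and almost prime integral points on principal homogeneous spaces}, Acta Math. 205 (2010).
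\bibitem[NT98]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).
\bibitem[San23]{San} T. Santens, \emph{Manin's conjecture for integral points on toric varieties}, arXiv:2312.13914.
\bibitem[Sch67]{Sch} A. Schinzel, \emph{On two theorems of Gelfond and some of their applications}, Acta Arith. 13 (1967).
\bibitem[Tao16]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem[Ter18]{Ter} J. Ter\"av\"ainen, \emph{On binary correlations of multiplicative functions}, Forum Math. Sigma 6 (2018).
\bibitem[Ter24]{Ter2} J. Ter\"av\"ainen, \emph{On the Liouville function at polynomial arguments}, Amer. J. Math. 146 (2024).
\bibitem[TT18]{TT} T. Tao and J. Ter\"av\"ainen, \emph{Odd order cases of the logarithmically averaged Chowla conjecture}, J. Th\'eor. Nombres Bordeaux 30 (2018).
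\end{thebibliography}
\end{document}
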